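# Every algebra embeds in a $*$-regular ring: a negative solution of Handelman's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Handelman asked whether every von Neumann regular ring with a proper involution is directly finite, or even unit-regular. We show that every algebra over a field embeds in a simple $*$-regular ring, so both answers are negative. We also prove that the variety of $*$-regular rings is generated by its artinian members, answering a question of Herrmann. This gives stably finite $*$-regular rings that are not unit-regular. Finally, we determine which Leavitt path algebras are Rickart $*$-rings, answering a question of Hazrat and Vaš.

## 1. Introduction

Rings are unital, except in Section 7. A $*$-ring is *$n$-proper* if $\sum_{j=1}^n a_j^*a_j=0$ forces all $a_j=0$. It is *proper* if it is $1$-proper, and *positive definite* if it is $n$-proper for all $n$. It is *$*$-regular* if it is proper and von Neumann regular. A ring is *directly finite* if $xy=1$ implies $yx=1$. Unit-regular rings are directly finite.

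Problem 48 of Goodearl's 1979 book [G], due to Handelman, asks whether every $*$-regular ring is directly finite, or even unit-regular. The positive assertion is known as Handelman's Conjecture [ARV, HV]. The best previous results are as follows.

- The conjecture holds when the projection lattice is complete (Kaplansky [K]) or countably complete (Amemiya–Halperin [AH], together with [G, Theorem 14.24]).
- It holds for the regular rings of finite Rickart $C^*$-algebras (Handelman [Ha]) and for Leavitt path algebras (Aranda Pino–Rangaswamy–Vaš [ARV]).
- In every $*$-regular ring, $x^*x=1$ implies $xx^*=1$ (Ara–Menal [AM]).
- Its analogue for graded rings fails (Hazrat–Vaš [HV]). Their example is graded regular but not regular.

A counterexample was proposed in [He3]. That ring contains the unilateral shift, a non-unitary isometry, so by [AM] it cannot be $*$-regular.

We disprove the conjecture by showing that $*$-regularity places no restriction at all on subalgebras.

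**Theorem A.** *Let $K$ be a field with an involution, possibly the identity, and let $A$ be a nonzero $K$-algebra. Then $A$ is a unital subalgebra of a simple $*$-regular $*$-algebra $R$ over $K$, with $|R|\le\max(|A|,\aleph_0)$. Moreover, $R$ can be chosen to be $n$-proper for every $n$ for which $K$ is $n$-proper.*

No involution on $A$ is involved. If $A$ has one, the embedding cannot in general preserve it, by [AM].

A regular ring embeds in a product of algebras over fields. Hence a ring embeds in a $*$-regular ring if and only if it embeds in a regular ring.

With Moore–Penrose inversion as an operation, $*$-regular rings form a variety. Herrmann [He2] asked whether this variety is generated by its artinian members. The problem was open even for the unit-regular members [He1]. The analogue without involution is due to Goodearl, Menal and Moncasi [GMM].

**Theorem B.** *Every $*$-regular ring is a $*$-homomorphic image of a $*$-regular subring of a product of simple artinian $*$-regular rings.*

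**Corollary.** *In characteristic zero and in every prime characteristic there exist:*

1. *a countable simple $*$-regular ring $R$ with $R\cong R\oplus R$ as right modules, which is therefore not directly finite;*
2. *a $*$-regular ring $B$ that is not unit-regular, although every $M_n(B)$ is directly finite.*

*In characteristic zero, $R$ can be chosen positive definite.*

*Proof.* For (1), apply Theorem A to the Leavitt algebra $L_K(1,2)$ over a prime field. For (2), let $B\to R$ be given by Theorem B. Matrix rings over $B$ embed in products of artinian rings, so they are directly finite. Unit-regularity passes to quotients, so $B$ is not unit-regular. ∎

Our last result solves the problem that closes [HV].

**Theorem C.** *Let $E$ be a graph and $K$ a positive definite field. The Leavitt path algebra $L_K(E)$ is a locally Rickart $*$-ring if and only if every cycle of $E$ is a loop and is the only edge ending at its vertex. It is a Rickart $*$-ring if and only if, in addition, $E^0$ is finite.*

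**Method.** To prove Theorem A, we let a regular algebra $S$ and its conjugate opposite act on one vector space in general position. Section 2 decides, in a self-dual way, which pairs of subspaces should span and which should meet in zero. Section 3 realizes these decisions. Section 4 shows that every definable subspace is then complementary to its formal orthogonal. In Section 5 the definable operators form the required ring.

The filtrations are modelled on torsion pairs for quiver representations. The formal orthogonal is a version of the duality of positive-primitive formulas [P]. We use no results from either theory.

**Standard facts.** A $*$-ring is $*$-regular if and only if each element $a$ has a Moore–Penrose inverse $a^\dagger$. This means that $aa^\dagger a=a$, that $a^\dagger aa^\dagger=a^\dagger$, and that $aa^\dagger$ and $a^\dagger a$ are self-adjoint. Such an inverse is unique. Ideals of $*$-regular rings are $*$-closed, and quotients are $*$-regular (see [He1, §2]). The ring $M_n(R)$ is $*$-regular exactly when $R$ is regular and $n$-proper. Hence $n$-properness passes to quotients of $*$-regular rings.

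## 2. Pencils and atoms

In Sections 2–5, fix a field $K$ with involution $\lambda\mapsto\bar\lambda$ and a nonzero regular $K$-algebra $S$. Let $S'=\{s^*:s\in S\}$ be its conjugate opposite algebra, so that $(st)^*=t^*s^*$ and $(\lambda s)^*=\bar\lambda s^*$. We also write $*$ for the inverse map $S'\to S$.

The letters $E,F,U$ denote finite-dimensional $K$-spaces. A linear map $\phi$ acts on tensor products over $K$ as $\phi\otimes1$. We write $E^*$ for the conjugate dual of $E$. In coordinates, $(K^n)^*=K^n$ and $\phi^*$ is the conjugate transpose.

Let $\mathcal L(E)$ be the set of finitely generated right $S$-submodules of $E\otimes S$. Define $\mathcal L'(E)$ in the same way using $S'$. By regularity, these submodules are direct summands. They are closed under finite sums, finite intersections, and images and preimages under linear maps [G, Chapters 1–2].

For a left $S$-module $V$ and $P\in\mathcal L(E)$, let $PV\subseteq E\otimes V$ be the image of $P\otimes_SV$. Since $V$ is flat, $P\mapsto PV$ commutes with the four operations just listed. The same applies to $S'$.

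For $P\in\mathcal L(E)$, define $P^\perp\in\mathcal L'(E^*)$ in coordinates by
$$P^\perp=\Big\{y\in (S')^n:\ \sum_j x_j^*y_j=0\text{ for all }x\in P\Big\}.$$
Define $\perp:\mathcal L'(E)\to\mathcal L(E^*)$ symmetrically. If $P=eS^n$ for an idempotent matrix $e$, then $P^\perp=(1-e^*)(S')^n$. The operation $\perp$ reverses inclusions and satisfies
$$P^{\perp\perp}=P,\qquad(\phi P)^\perp=(\phi^*)^{-1}P^\perp,\qquad(\phi^{-1}P)^\perp=\phi^*P^\perp. \tag{1}$$
In particular, $\phi P\subseteq P_1$ if and only if $\phi^*P_1^\perp\subseteq P^\perp$.

A **pencil** is a triple $X=(E,P,Q)$ with $P\in\mathcal L(E)$ and $Q\in\mathcal L'(E)$. Its dimension is $\dim E$. We write $E_X,P_X,Q_X$ when necessary. A **morphism** $X\to Y$ is a linear map $\phi:E_X\to E_Y$ with $\phi P_X\subseteq P_Y$ and $\phi Q_X\subseteq Q_Y$. A bijective morphism need not be an isomorphism.

For $U\subseteq E$, with inclusion $i$ and quotient map $q$, define the subpencil, quotient and dual by
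$$X|U=(U,i^{-1}P,i^{-1}Q),\qquad X/U=(E/U,qP,qQ),\qquad X^*=(E^*,Q^\perp,P^\perp).$$
By (1), duality reverses morphisms and exchanges subpencils with quotients. For $U\subseteq U'$, the modular law gives $(X|U')/U=(X/U)|(U'/U)$.

### Signs

Consider the isomorphism classes $[E,P]$ of pairs with $P\in\mathcal L(E)$. Put $[E,P]\preceq[E_1,P_1]$ if some linear bijection $\phi:E\to E_1$ satisfies $\phi P\subseteq P_1$.

If a linear automorphism $\phi$ of $E$ satisfies $\phi P\subseteq P$, then $\phi P=P$, because $\phi^{-1}$ is a polynomial in $\phi$. Thus $\preceq$ is a partial order, and
$$[E,P]=[E_1,P_1],\quad \phi\text{ bijective},\quad \phi P\subseteq P_1\quad\Longrightarrow\quad\phi P=P_1. \tag{2}$$

Fix any total order $\le$ extending $\preceq$. The **sign** of $X=(E,P,Q)$ is $-1$, $0$ or $1$ according as $[E,P]$ is less than, equal to, or greater than $[E^*,Q^\perp]$. The pencils $X$ and $X^*$ have opposite signs.

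### Atoms

We define atoms by recursion on dimension. A nonzero pencil $X$ is an **atom** if, for every $0\ne U\subsetneq E$,

- $X|U$ is not an atom of sign $\ge0$, and
- $X/U$ is not an atom of sign $\le0$.

By induction, duals of atoms are atoms.

Let $\mathcal T$ be the class of pencils admitting a chain $0=U_0\subset\dots\subset U_r=E$ whose factors $(X|U_j)/U_{j-1}$ are atoms of sign $\ge0$. Define $\mathcal F$ in the same way with sign $\le0$. Both classes contain the zero pencil and are closed under extensions. Duality exchanges them.

Call $X$ **pure** if no quotient of $X$, including $X$ itself, is an atom of sign $\le0$. Quotients of pure pencils are pure. The quotient of any atom by a nonzero subspace is also pure.

**Lemma 1.** *Pure pencils belong to $\mathcal T$. Every pencil $X$ has a subspace $U$ with $X|U$ pure and $X/U\in\mathcal F$.*

*Proof.* We first show, by induction on dimension, that every $X$ has a subspace $U$ with $X|U\in\mathcal T$ and $X/U\in\mathcal F$. This is clear for atoms and for zero. Otherwise there is $0\ne U_0\subsetneq E$ such that $X|U_0$ is an atom of sign $\ge0$ or $X/U_0$ is an atom of sign $\le0$. Apply induction to $X/U_0$ in the first case and to $X|U_0$ in the second.

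A pure pencil has no nonzero quotient in $\mathcal F$, so it belongs to $\mathcal T$. For the last assertion, take $U$ minimal with $X/U\in\mathcal F$. ∎

**Lemma 2.**

(a) *A nonzero morphism from an atom of sign $\ge0$ to an atom of sign $\le0$ is an isomorphism.*

(b) *Every morphism from a pure pencil to a member of $\mathcal F$ is zero.*

*Proof.* (a) Let $\phi:X\to Y$ be such a morphism. We use induction on $\dim X+\dim Y$.

Suppose $N=\ker\phi\ne0$. Then $X/N$ is nonzero and pure. By Lemma 1, it has a subpencil $Z$ that is an atom of sign $\ge0$. By induction, the injective morphism $Z\to Y$ is an isomorphism. Since $X/N\to Y$ is injective, $X/N=Z\cong Y$. This contradicts purity.

So $\phi$ is injective. The same argument applies to $\phi^*:Y^*\to X^*$, so $\phi$ is bijective. The maps $\phi,\phi^*$ and the assumptions on signs give
$$[E_X,P_X]\le[E_Y,P_Y]\le[E_Y^*,Q_Y^\perp]\le[E_X^*,Q_X^\perp]\le[E_X,P_X].$$
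All these classes are equal. By (2), $\phi P_X=P_Y$ and $\phi^*Q_Y^\perp=Q_X^\perp$. Hence $\phi$ is an isomorphism.

(b) Suppose there is a nonzero morphism from a pure pencil $X$ to a member of $\mathcal F$. Take the first term of the filtration that contains its image. This yields a nonzero morphism $\phi$ from $X$ to an atom $Y$ of sign $\le0$. The nonzero pure pencil $X/\ker\phi$ contains an atom of sign $\ge0$. By (a), that atom maps isomorphically onto $Y$. As before, $X/\ker\phi\cong Y$, contradicting purity. ∎

## 3. A space realizing the signs

**Proposition 3.** *There is a $K$-space $V$, with a faithful $K$-linear action of $S$ and a $K$-linear action of $S'$, such that*
$$PV+QV=E\otimes V\quad\text{for }(E,P,Q)\in\mathcal T,\qquad PV\cap QV=0\quad\text{for }(E,P,Q)\in\mathcal F.$$

The two actions are not required to commute.

*Proof.* Each property passes from $X|U$ and $X/U$ to $X$. It therefore suffices to arrange them for atoms.

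Consider triples $(V_1,V_2,\Gamma)$, where $V_1$ is a left $S$-module, $V_2$ is a left $S'$-module, and $\Gamma$ is a $K$-subspace of $W=V_1\oplus V_2$. For a pencil $X$, put
$$X(W)=P_XV_1\oplus Q_XV_2\subseteq E_X\otimes W.$$
Call the triple *admissible* if $Y(W)\cap(E_Y\otimes\Gamma)=0$ for every atom $Y$ of sign $\le0$. The triple $(S,S',0)$ is admissible. Unions of chains of admissible triples are admissible.

Take an admissible triple, an atom $X=(E,P,Q)$ of sign $\ge0$, and $w\in E\otimes W$ with
$$w\notin X(W)+E\otimes\Gamma. \tag{3}$$
We construct an admissible extension in which (3) fails.

Choose generators $p_1,\dots,p_r$ of $P$ and $q_1,\dots,q_r$ of $Q$. Put $N=S^r\oplus(S')^r$, and regard $p=(p_1,\dots,p_r,q_1,\dots,q_r)$ as an element of $E\otimes N$. For any pencil $Y$ and linear map $\phi:E\to E_Y$,
$$\phi p\in Y(N)\iff\phi\text{ is a morphism }X\to Y. \tag{4}$$
Set
$$W^+=W\oplus N,\qquad\Gamma^+=\Gamma+\{\alpha(w-p):\alpha\in\operatorname{Hom}_K(E,K)\}.$$
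Then $w=p+(w-p)\in X(W^+)+E\otimes\Gamma^+$.

To check admissibility, let $Y$ be an atom of sign $\le0$. Every element of $E_Y\otimes\Gamma^+$ has the form $\gamma+\phi(w-p)$, with $\gamma\in E_Y\otimes\Gamma$ and $\phi:E\to E_Y$ linear. Suppose such an element lies in $Y(W^+)$. Its $N$-component shows, by (4), that $\phi$ is a morphism. Its $W$-component gives $\gamma+\phi w\in Y(W)$.

If $\phi\ne0$, then $\phi$ is an isomorphism by Lemma 2(a). This gives $\phi^{-1}\gamma+w\in X(W)$, contrary to (3). So $\phi=0$. Then $\gamma=0$, by admissibility of the original triple.

By transfinite recursion, treat in this way all pairs $(X,w)$ belonging to a given triple. Start from $(S,S',0)$, repeat this process countably many times, and take the union. We obtain an admissible triple with $S\subseteq V_1$ in which (3) never holds.

Put $V=W/\Gamma$. The natural map $X(W)\to E_X\otimes V$ is surjective for atoms of sign $\ge0$ and injective for atoms of sign $\le0$. The one-dimensional pencils $(K,S,0)$ and $(K,0,S')$ are atoms of sign $0$. Hence both $V_1\to V$ and $V_2\to V$ are bijective. Transport the two actions to $V$. The natural map then becomes the sum map $PV\oplus QV\to E\otimes V$, which proves the proposition. ∎

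Fix this space $V$ for Sections 4 and 5.

## 4. Formal orthogonals are complements

Fix $n\ge1$ such that $K$ is $n$-proper. The value $n=1$ is always allowed.

A **form** on a pencil $X=(E,P,Q)$ is a pair of linear maps $g:E\to E^*$ and $\ell:E\to K^n$ such that
$$gP\subseteq Q^\perp,\qquad g+g^*=\ell^*\ell.$$
The first condition is equivalent to $g^*Q\subseteq P^\perp$. The next lemma is what makes our involution proper.

**Lemma 4.** *Every form on a pure pencil is zero.*

*Proof.* We begin with two observations about a form $(g,\ell)$ on any pencil.

First, it restricts to a form $(i^*gi,\ell i)$ on each subpencil, by (1).

Second, suppose $gu=0$. Then $(\ell u)^*(\ell u)=u^*(g+g^*)u=0$. So $\ell u=0$, and hence $g^*u=0$. It follows that $g=q^*\bar gq$ and $\ell=\bar\ell q$, where $q:E\to E/\ker g$ is the quotient map. By (1), $(\bar g,\bar\ell)$ is a form on the quotient pencil.

Now let $(g,\ell)$ be a nonzero form on a pure pencil $X$ of least possible dimension. Minimality and the second observation give the following.

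> (†) Let $Z$ be either $X$ or a subpencil of $X$ that is an atom. A form on $Z$ whose first component is not bijective is zero.

Indeed, such a form descends to a pure pencil of smaller dimension than $X$. In particular, $g$ is bijective.

By Lemma 1, $X$ has a subpencil $Z=(U,P_Z,Q_Z)$ that is an atom of sign $\ge0$. Let $i:U\to E$ be the inclusion and put $g_U=i^*gi$.

*Case 1: $g_U$ is not bijective.* By (†), $\ell i=0$, so $i^*g=-i^*g^*$. We have
$$i^*gP\subseteq i^*Q^\perp=Q_Z^\perp,\qquad i^*g^*Q\subseteq i^*P^\perp=P_Z^\perp.$$
Thus $i^*g$ is a morphism $X\to Z^*$. It is nonzero because $g$ is bijective. Since $Z^*\in\mathcal F$, this contradicts Lemma 2(b).

*Case 2: $g_U$ is bijective.* Since $g_UP_Z\subseteq Q_Z^\perp$, the sign of $Z$ is $\le0$, and hence equals $0$. By (2), $g_UP_Z=Q_Z^\perp$. Put
$$r=1-i\,g_U^{-1}i^*g.$$
As $i^*gP\subseteq Q_Z^\perp=g_UP_Z$, we have $rP\subseteq P$. Also $ri=0$ and $i^*gr=0$, and the latter implies $r^*gr=gr$. Therefore
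$$grP\subseteq Q^\perp,\qquad gr+(gr)^*=r^*(g+g^*)r=(\ell r)^*(\ell r).$$
So $(gr,\ell r)$ is a form on $X$ whose first component kills $U$. By (†), $gr=0$. Thus $r=0$, so $U=E$. Then $X=Z$ is an atom of sign $0$, contradicting purity. ∎

For a pencil $X=(E,P,Q)$ and a linear map $\ell:E\to F$, put
$$D(X,\ell)=\ell(PV\cap QV)\subseteq F\otimes V,$$
$$D^\circ(X,\ell)=(\ell^*)^{-1}(Q^\perp V+P^\perp V)\subseteq F^*\otimes V.$$
A pair $(D,D^\circ)$ arising in this way is a **dual pair over $F$**. We do not assume that $D$ determines $D^\circ$.

**Lemma 5.** *For $P\in\mathcal L(F)$, the pair $(PV,P^\perp V)$ is a dual pair. Direct sums of dual pairs are dual pairs. If $(D,D^\circ)$ and $(C,C^\circ)$ are dual pairs over $F$, then the following are dual pairs, for linear maps $\phi$ out of $F$ and $\psi$ into $F$:*
$$(D^\circ,D),\qquad(\phi D,(\phi^*)^{-1}D^\circ),\qquad(\psi^{-1}D,\psi^*D^\circ),$$
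$$(C+D,\ C^\circ\cap D^\circ),\qquad(C\cap D,\ C^\circ+D^\circ).$$

*Proof.* For the first assertion, use $X=(F,P,F\otimes S')$ and $\ell=1$. Direct sums are immediate. For the image under $\phi$, replace $\ell$ by $\phi\ell$.

To interchange $D$ and $D^\circ$, define $\theta:F^*\oplus E^*\to E^*$ by $\theta(v,\eta)=\ell^*v-\eta$. Let $\pi:F^*\oplus E^*\to F^*$ be the projection, and put
$$\widetilde X=\big(F^*\oplus E^*,\ (F^*\otimes S)\oplus Q^\perp,\ \theta^{-1}P^\perp\big).$$
Then $D(\widetilde X,\pi)=D^\circ$. The orthogonals of the two submodules in $\widetilde X$ are $0\oplus Q$ and $\theta^*P$. Hence $w\in D^\circ(\widetilde X,\pi)$ exactly when
$$(w,0)=(0,y)+(\ell x,-x)\quad\text{for some }x\in PV,\ y\in QV.$$
This says $w\in D$.

Preimages now follow from images by interchanging. Sums and intersections follow from direct sums, using the addition map and the diagonal map. ∎

**Proposition 6.** *Every dual pair $(D,D^\circ)$ over $K^n$ satisfies $V^n=D\oplus D^\circ$.*

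*Proof.* Let the pair arise from $X=(E,P,Q)$ and $\ell:E\to K^n$. Put $m=\ell^*\ell$. On $E\oplus E^*$ define
$$\sigma(\xi,\eta)=(\xi,\eta+m\xi),\qquad\lambda(\xi,\eta)=\ell\xi,$$
and consider the pencil
$$\Delta=\big(E\oplus E^*,\ P\oplus Q^\perp,\ \sigma(Q\oplus P^\perp)\big).$$
We claim that
$$D(\Delta,\lambda)=D\cap D^\circ,\qquad D^\circ(\Delta,\lambda)=D+D^\circ. \tag{5}$$

The space $D(\Delta,\lambda)$ consists of the vectors $\ell\xi$ with $\xi\in PV\cap QV$ and $\ell^*\ell\xi\in Q^\perp V+P^\perp V$. This proves the first equality. For the second, note that $\lambda^*v=(\ell^*v,0)$ and
$$P_\Delta^\perp=P^\perp\oplus Q,\qquad Q_\Delta^\perp=\{(\eta-mx,x):\eta\in Q^\perp,\ x\in P\}.$$
So $v\in D^\circ(\Delta,\lambda)$ exactly when $\ell^*(v+\ell x)\in Q^\perp V+P^\perp V$ for some $x\in PV\cap QV$. This proves (5).

By Lemma 1, choose $U$ with $Y=\Delta|U$ pure and $\Delta/U\in\mathcal F$. Write the inclusion $U\to E\oplus E^*$ as $(a,b)$. Then
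$$aP_Y\subseteq P,\qquad bP_Y\subseteq Q^\perp,\qquad aQ_Y\subseteq Q,\qquad(ma-b)Q_Y\subseteq P^\perp.$$
Put $g=a^*b$ and $h=a^*(ma-b)$. By (1), both $g$ and $h^*$ map $P_Y$ into $Q_Y^\perp$, and both $g^*$ and $h$ map $Q_Y$ into $P_Y^\perp$.

Since $g+h=(\ell a)^*(\ell a)$ is self-adjoint, we have $g-h^*=g^*-h$. This map is therefore a morphism $Y\to Y^*$. Here $Y$ is pure and $Y^*\in\mathcal F$, so the morphism is zero by Lemma 2(b). Thus $h=g^*$, and $(g,\ell a)$ is a form on $Y$. Lemma 4 gives $\ell a=0$.

Consequently $\lambda=\bar\lambda q$, where $q:\Delta\to\Delta/U$ is the quotient morphism. Since $q$ and $q^*$ are morphisms,
$$D(\Delta,\lambda)\subseteq D(\Delta/U,\bar\lambda),\qquad D^\circ(\Delta,\lambda)\supseteq D^\circ(\Delta/U,\bar\lambda).$$
Now $\Delta/U\in\mathcal F$ and $(\Delta/U)^*\in\mathcal T$. By Proposition 3, the two right-hand sides are $0$ and $V^n$. Apply (5). ∎

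## 5. Proof of Theorem A

For $a,b\in\operatorname{End}_K(V)$, put
$$G(a)=\{(v,av):v\in V\},\qquad G^\circ(b)=\{(-bw,w):w\in V\}.$$
Call $(a,b)$ an **adjoint pair** if $(G(a),G^\circ(b))$ is a dual pair over $K^2$. Let $R_0$ be the set of first components of adjoint pairs. All constructions of dual pairs below use Lemma 5.

**Step 1: $S\subseteq R_0$.** Given $s\in S$, let $P$ be generated by the column $(1,s)$. Then $PV=G(s)$ and $P^\perp V=G^\circ(s^*)$. So $(s,s^*)$ is an adjoint pair. In particular, so is $(\lambda,\bar\lambda)$ for $\lambda\in K$.

**Step 2: $R_0$ is a $*$-algebra.** Let $(a_j,b_j)$, for $1\le j\le t$, be adjoint pairs. Take the direct sum of their dual pairs, and take its preimage under the map that repeats one input coordinate $t$ times. This gives the dual pair
$$\Big(\{(v,a_1v,\dots,a_tv)\},\ \big\{\big(-\textstyle\sum_jb_jw_j,\ w_1,\dots,w_t\big)\big\}\Big). \tag{6}$$
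For $t=2$, its image under $(x_0,x_1,x_2)\mapsto(x_0,x_1+x_2)$ shows that $(a_1+a_2,b_1+b_2)$ is an adjoint pair.

For products, take instead the preimage of the direct sum under $(x_0,x_1,x_2)\mapsto(x_0,x_1,x_1,x_2)$. This gives
$$\big(\{(v,a_1v,a_2a_1v)\},\ \{(-b_1w_1,\ w_1-b_2w_2,\ w_2)\}\big).$$
Its image under $(x_0,x_1,x_2)\mapsto(x_0,x_2)$ is $(G(a_2a_1),G^\circ(b_1b_2))$.

If $(a,b)$ is an adjoint pair, so is $(b,a)$. To see this, interchange the two subspaces and apply $(x_0,x_1)\mapsto(x_1,-x_0)$.

Projecting to the second coordinate shows that $(\operatorname{im}a,\ker b)$ and $(\operatorname{im}b,\ker a)$ are dual pairs over $K$. Proposition 6, with $n=1$, gives
$$V=\operatorname{im}a\oplus\ker b=\operatorname{im}b\oplus\ker a. \tag{7}$$
In particular, $a=0$ forces $b=0$. So $a$ determines $b$. Setting $a^*=b$ makes $R_0$ a $*$-algebra over $K$.

**Step 3: $R_0$ is regular.** Let $(a,b)$ be an adjoint pair. By (7), the restrictions $a:\operatorname{im}b\to\operatorname{im}a$ and $b:\operatorname{im}a\to\operatorname{im}b$ are bijective. Let $c$ be the inverse of the first, extended by zero on $\ker b$. Let $d$ be the inverse of the second, extended by zero on $\ker a$. By Lemma 5, the following two spaces form a dual pair:
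$$\big(G(a)\cap(\operatorname{im}b\oplus V)\big)+(0\oplus\ker b)=\{(cw,w):w\in V\},$$
$$\big(G^\circ(b)+(\ker a\oplus0)\big)\cap(V\oplus\operatorname{im}a)=\{(v,-dv):v\in V\}.$$
Swapping the coordinates shows that $(c,d)$ is an adjoint pair. Thus $c\in R_0$, and $aca=a$.

**Step 4: $R_0$ is $n$-proper whenever $K$ is.** Suppose $\sum_{j=1}^na_j^*a_j=0$. The image of (6), with $t=n$, under projection to the last $n$ coordinates is
$$\Big(\{(a_1v,\dots,a_nv):v\in V\},\ \big\{(w_1,\dots,w_n):\textstyle\sum_ja_j^*w_j=0\big\}\Big).$$
The first space is contained in the second. By Proposition 6 it is zero, so all $a_j=0$.

We have embedded $S$ in a $*$-regular algebra with the required properness.

**Step 5: simplicity and cardinality.** Given $A$, choose an infinite cardinal $\kappa\ge\dim_KA$. Let $S$ be the quotient of $\operatorname{End}_K(A^{(\kappa)})$ by the ideal of operators of rank less than $\kappa$. This algebra is simple and regular. Each nonzero element of $A$ acts with rank $\kappa$, so $A$ embeds in $S$.

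Construct $R_0\supseteq S$ as above, and let $R_1$ be its quotient by a maximal ideal. Then $R_1$ is simple and $*$-regular, and is $n$-proper whenever $K$ is. It contains $S$, because $S$ is simple.

Finally, close $A\subseteq R_1$ under the ring operations, $*$ and $\dagger$. Along the way, adjoin for each nonzero $x$ finitely many elements $u_j,v_j$ with $\sum u_jxv_j=1$. After countably many rounds we obtain the required $R$, with $|R|\le\max(|A|,\aleph_0)$. ∎

## 6. Proof of Theorem B

The new ingredient is a noncommutative analogue of the Amer–Brumer theorem on pairs of quadratic forms. It allows any number of forms.

Let $k$ be a field, and let $W$ be a $k$-space with a linear map $*$ satisfying $w^{**}=w$. The tensor algebra $T(W)$ is a free algebra with an induced involution. Let $\mathbb D$ be its free skew field of fractions. The involution extends to $\mathbb D$, because $\mathbb D$ is obtained by universally inverting the full matrices [C].

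Call a matrix $M$ *linear* if its entries lie in $k\oplus W$. For a space $U$ of columns over $k$, let $M[U]$ be the sum of the images of $U$ under the coefficient matrices of $M$, including the constant one. We use two standard results.

- **(F1)** Every column over $\mathbb D$ has the form $cM^{-1}b$, where $M$ is linear and invertible over $\mathbb D$, and $b,c$ have entries in $k$ [CR].
- **(F2)** If a square linear matrix $M$ is singular over $\mathbb D$, then $\dim M[U]<\dim U$ for some $U$. Equivalently, $M$ is equivalent over $k$ to a hollow matrix [C, Corollary 6.3.6].

**Lemma 7.** *Let $H=H^*$ be a linear $n\times n$ matrix with $v^THv\ne0$ for all $0\ne v\in k^n$. Then $\xi^*H\xi\ne0$ for all $0\ne\xi\in\mathbb D^n$.*

*Proof.* Suppose $\xi\ne0$ and $\xi^*H\xi=0$. By (F1), we can write $\xi=cz$, where $c$ has entries in $k$ and $z$ spans the kernel of a linear $m\times(m+1)$ matrix $\tau$ of rank $m$ over $\mathbb D$. For example, take $\tau=(M,-b)$. Choose such a presentation with $m\ge0$ least. It has three properties.

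(i) *The entries of $z$ are linearly independent over $k$.* Otherwise $z\in U\otimes\mathbb D$ for some $U\subsetneq k^{m+1}$. Restricting $\tau$ to $U$ and discarding redundant rows would reduce $m$.

(ii) *If $U\subsetneq k^{m+1}$, then $\dim\tau[U]\ge\dim U$.* Otherwise $\tau$ has a nonzero kernel vector in $U\otimes\mathbb D$, contrary to (i). Also $\tau[k^{m+1}]=k^m$, because $\tau$ has rank $m$.

(iii) *If $0\ne U_0\subseteq k^m$, then $\dim\tau^*[U_0]>\dim U_0$.* Since $\tau^*$ is injective, the annihilator $U$ of $\tau^*[U_0]$ is a proper subspace of $k^{m+1}$. The space $\tau[U]$ annihilates $U_0$. By (ii), $m+1-\dim\tau^*[U_0]\le m-\dim U_0$.

Put $H'=c^THc$. The column space of $\tau^*$ is $\{v:z^*v=0\}$, so it contains $H'z$. Hence the square linear matrix
$$\Theta=\begin{pmatrix}H'&-\tau^*\\ \tau&0\end{pmatrix}$$
is singular. By (F2), choose $U\subseteq k^{m+1}\oplus k^m$ with $\dim\Theta[U]<\dim U$. Let $U_1$ be its projection to $k^{m+1}$, and let $U_0=\{y:(0,y)\in U\}$.

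The space $\Theta[U]$ contains $\tau^*[U_0]\oplus0$, and its second projection is $\tau[U_1]$. Therefore
$$\dim\tau^*[U_0]+\dim\tau[U_1]\le\dim\Theta[U]<\dim U_0+\dim U_1.$$
By (ii) and (iii), this forces $U_0=0$, $U_1=k^{m+1}$ and $\dim\Theta[U]=m$. Thus $U=\{(v,dv)\}$ and $\Theta[U]=\{(ey,y)\}$ for matrices $d,e$ over $k$. It follows that
$$H'=\tau^*d+e\tau.$$

Apply this identity and its adjoint to $z$. We get $\tau^*(d-e^T)z=0$. Injectivity of $\tau^*$ and (i) give $e=d^T$.

Let $N=\ker d$. For $v\in N$ we now have $(cv)^TH(cv)=0$, so $cv=0$. Then $0=H'v=d^T\tau v$. Hence $\tau[N]\subseteq\ker d^T$, a space of dimension $\dim N-1$. By (ii), $N=k^{m+1}$. Thus $c=0$, contradicting $\xi\ne0$. ∎

**Proposition 8.** *Let $R$ be a proper $*$-ring that is an algebra over a prime field $k$. Then $R$ acts faithfully on an anisotropic hermitian space over a division ring with involution, with $r^*$ acting as the adjoint of $r$.*

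*Proof.* Let $W=\{[r]:r\in R\}$ be a copy of the $k$-space $R$, with $[r]^*=[r^*]$, and form $\mathbb D$ as above. On $\mathcal H=R\otimes_k\mathbb D$ put
$$\langle x\otimes\alpha,\ y\otimes\beta\rangle=\alpha^*[x^*y]\beta.$$
For linearly independent $x_1,\dots,x_n\in R$, the matrix $([x_i^*x_j])$ satisfies the hypothesis of Lemma 7, because $R$ is proper. So this hermitian form is anisotropic. Left multiplication gives the required action. ∎

The passage from a representation to artinian rings is Tyukavkin's approximation method [T], developed in [M, HS]. We include the argument.

*Proof of Theorem B.* First suppose that the $*$-regular ring $R$ is an algebra over a prime field. Take $\mathcal H$ from Proposition 8. For each nonzero finite-dimensional subspace $F\subseteq\mathcal H$, the ring $\operatorname{End}_{\mathbb D}(F)$ is simple artinian and $*$-regular.

Let $B\subseteq\prod_F\operatorname{End}_{\mathbb D}(F)$ consist of the families $(b_F)$ for which there is $r\in R$ with the following property: for every $x\in\mathcal H$,
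$$b_Fx=rx\quad\text{and}\quad b_F^*x=r^*x\qquad\text{for all sufficiently large }F.$$
Then $B$ is a $*$-subring, and $(b_F)\mapsto r$ is a well-defined $*$-homomorphism. It is onto, since we may take $b_F$ to be the orthogonal compression of $r$ to $F$.

The equation $y=r^\dagger x$ is equivalent to
$$r^*ry=r^*x\quad\text{and}\quad y=r^*w\text{ for some }w.$$
These conditions involve only finitely many vectors. So they hold with $b_F$ in place of $r$ for large $F$, and then $b_F^\dagger x=r^\dagger x$. The same applies to $r^*$. Thus $B$ is closed under $\dagger$, and so it is $*$-regular.

A general $*$-regular ring $R$ embeds in the product of its primitive quotients $R_j$. The centre of each $R_j$ is a field, so we have surjections $B_j\to R_j$ as above. The preimage of $R$ in $\prod_jB_j$ is closed under $*$ and $\dagger$, and it maps onto $R$. ∎

## 7. Proof of Theorem C

Here $E$ is a graph and $L=L_K(E)$. A $*$-ring is a *Rickart $*$-ring* if the right annihilator of each element is generated by a projection. It is a *locally Rickart $*$-ring* if all its corners by projections are Rickart $*$-rings. We use the following known facts.

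- It suffices to test the corners $uLu$, where $u$ is a finite sum of distinct vertices. In these corners, right annihilators of elements are generated by idempotents [HV, §§2, 4].
- If $M_2(A)$ is a Rickart $*$-ring, then $1+x^*x$ is invertible for every $x\in A$ [HV, §5].
- The algebra $L$ is positive definite [ARV, Proposition 2.4].
- Leavitt path algebras of acyclic graphs are locally finite-dimensional [AR].

Rickart $*$-rings are unital, and $L$ is unital exactly when $E^0$ is finite. So only the local statement needs proof.

**Necessity.** Suppose $c$ is a cycle based at $v$, and either $|c|\ge2$ or $v$ receives two distinct edges. Then there are $\alpha,\beta\in Lv$ with $\alpha^*\alpha=\beta^*\beta=v$ and $\alpha^*\beta=0$. In the first case take $v$ and the last edge of $c$. In the second case take the two edges. The corner by $\alpha\alpha^*+\beta\beta^*$ is $*$-isomorphic to $M_2(vLv)$.

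If this corner were a Rickart $*$-ring, the element
$$z=v+(v+c)^*(v+c)=3v+c+c^*$$
would have an inverse $y$ in $vLv$. Since $y=y^*\ne0$, its top homogeneous component $y_d$ has degree $d\ge0$. The component of $zy$ in degree $d+|c|>0$ is $cy_d$. This is nonzero, since $c^*cy_d=y_d$. That contradicts $zy=v$.

**Sufficiency.** Let $C$ be the set of vertices on cycles, and let $c_v$ be the loop at $v\in C$. Let $I_0$ be the ideal generated by $E^0\setminus C$. Let $I$ be generated by $I_0$ and the projections $p_v=v-c_vc_v^*$. Every edge other than the loops $c_v$ lies in $I_0$, and the defining relations give
$$L/I\cong\bigoplus_{v\in C}K[t,t^{-1}].$$

We claim that $I$ is locally finite-dimensional. This property passes from a corner $fLf$ to the ideal $LfL$, and it is preserved by sums of ideals and by extensions. For $w\notin C$, every path from $w$ avoids $C$. So $wLw$ is a corner of the Leavitt path algebra of an acyclic graph, and $I_0$ has the property. The corner of $L/I_0$ by $p_v$ is spanned by $p_v$, so $I/I_0$ has it too. This proves the claim.

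Let $e\in uLu$ be idempotent. Idempotents of $L/I$ are self-adjoint, so $x=e-e^*$ lies in $I$. Hence $z=u+x^*x$ is algebraic over $K$. It is not a zero divisor in $uLu$, by positive definiteness. So it is invertible there.

Since $ez=ze=ee^*e$, Kaplansky's formula $p=ee^*z^{-1}$ defines a projection with $pe=e$ and $ep=p$. Thus every right ideal of $uLu$ generated by an idempotent is generated by a projection. Therefore $uLu$ is a Rickart $*$-ring. ∎
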